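# Complete bipartite subgraphs and the strong chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega_b(G)$ be the largest order of a complete bipartite subgraph of a graph $G$. Markström conjectured that the strong chromatic number of $G$ is at most $\omega_b(G)+1$. We disprove this for every maximum degree $\Delta\geqslant4$. On the other hand, we use the polynomial method to show that if $p$ is a large prime and $\Delta\leqslant (p-1)/2+p^{1/100}$, then $G$ is strongly $(p-1)$-colourable if and only if $\omega_b(G)\leqslant p-1$.

## 1. Introduction

Around 1990 N. Alon [A88, A92] and M. R. Fellows [F] introduced the following notion. Given a graph $G$ and a positive integer $k$, add fewer than $k$ isolated vertices so that the order becomes a multiple of $k$. Then $G$ is *strongly $k$-colourable* if, for every partition of the vertices into sets of size $k$, some proper $k$-colouring uses every colour on every set. The least such $k$ is the *strong chromatic number* $s\chi(G)$.

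Let $\Delta=\Delta(G)\geqslant1$ be the maximum degree. Alon [A92] showed that $s\chi(G)=O(\Delta)$, and P. E. Haxell [H04, H08] proved that
$$s\chi(G)\leqslant 3\Delta-1\quad\text{and}\quad s\chi(G)\leqslant(11/4+o(1))\Delta .$$
The strong colouring conjecture (see [ABZ]) asserts that $s\chi(G)\leqslant2\Delta$. For graphs of order $n$, M. Axenovich and R. Martin [AM] verified it when $\Delta\geqslant n/6$, and A. Lo and N. Sanhueza-Matamala [LS] obtained it asymptotically when $\Delta$ is linear in $n$. The graph polynomial of Alon and M. Tarsi [AT] was used in this area by H. Fleischner and M. Stiebitz [FS], who showed that cycles of length divisible by 3 are strongly 3-colourable.

There is a simple obstruction to strong colourability. Put
$$\omega_b(G)=\max\{a+b:\ a,b\geqslant1\text{ and }K_{a,b}\subseteq G\},$$
so that $\Delta+1\leqslant\omega_b(G)\leqslant2\Delta$. If $k<\omega_b(G)$, we may place the two sides of a $K_{a,b}$ with $a+b=k+1$ in two sets of the partition, and then $k$ colours do not suffice. Hence
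$$s\chi(G)\geqslant\omega_b(G).\tag{1.1}$$
K. Markström proposed that this obstruction determines $s\chi(G)$ to within one.

**Conjecture 1.1** (Markström [M, §9.4]; see also [JJM]). *Every graph $G$ with at least one edge satisfies $s\chi(G)\leqslant\omega_b(G)+1$.*

Our first theorem settles this in the negative.

**Theorem 1.1.** *For all integers $q\geqslant2$ and $r\geqslant1$ there is a $qr$-regular graph $G$ with*
$$\omega_b(G)=(q+1)r\quad\text{and}\quad s\chi(G)\geqslant\left\lceil\frac{(3q+1)r}2\right\rceil.\tag{1.2}$$

*Remark* 1.1. Taking $r=1$, we see that Conjecture 1.1 fails for every $\Delta\geqslant4$, and that $s\chi(G)/\omega_b(G)$ can exceed any constant below $3/2$.

These examples all have $\omega_b(G)\leqslant3\Delta/2$. Our main theorem shows that the situation is different when $\omega_b(G)$ is close to $2\Delta$.

**Theorem 1.2.** *Let $p$ be a sufficiently large prime, and let $G$ be a graph with*
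$$1\leqslant\Delta(G)\leqslant\frac{p-1}2+p^{1/100}.\tag{1.3}$$
*Then $G$ is strongly $(p-1)$-colourable if and only if $\omega_b(G)\leqslant p-1$. In that case the union of $G$ with any vertex-disjoint cliques of order at most $p-1$ is even $(p-1)$-choosable.*

Together with (1.1), this has the following immediate consequence.

**Corollary 1.1.** *Let $\Delta$ be sufficiently large, and suppose that $\omega_b(G)\geqslant2\Delta-\Delta^{1/100}$. If $\omega_b(G)+1$ is prime, then $s\chi(G)=\omega_b(G)$. If $\omega_b(G)+2$ is prime, then $s\chi(G)\leqslant\omega_b(G)+1$.*

*Remark* 1.2. The range $2\Delta\leqslant p-1$ of Theorem 1.2 needs only Section 2. The substance of the theorem lies in the range where there are fewer than $2\Delta$ colours. We have not optimized the exponent $1/100$. Theorem 1.1 with $q=2$ and $r=\lceil2p/7\rceil$ shows that the bound in (1.3) cannot be raised to $4p/7+2$. We do not decide Conjecture 1.1 for $\Delta=3$, nor the strong colouring conjecture in general.

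Section 2 gives an algebraic criterion for strong colourability, and Section 3 describes operations on graphs which allow us to verify it. The two theorems are proved in Section 4.

## 2. An Auxiliary Theorem

From now on $p$ is an odd prime and $F=\mathbb Z/p\mathbb Z$. For a loopless multigraph $H$ put
$$Q_H=\prod_{uv\in E(H)}(x_u-x_v),$$
and for a set $S$ of vertices let $V_S$ be the Vandermonde product in the variables $x_v$ ($v\in S$). The overall signs of these polynomials do not matter.

For an integer-valued function $w$ on the vertices, let $M(w)$ be the space of polynomials over $F$ having degree at most $w(v)$ in each $x_v$. The operator $D=\sum_v\partial/\partial x_v$ acts on $M(w)$, and we have $D^p=0$ and $DQ_H=0$. We call $P\in M(w)$ *essential in $M(w)$* if $P\notin DM(w)$.

A *morphism* is a linear map $M(w)\to M(w')$ commuting with $D$. Clearly,
$$\text{if a morphism sends }P\text{ to an essential polynomial, then }P\text{ is essential.}\tag{2.1}$$

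**Theorem 2.1.** *Let $G$ be a graph with $\Delta(G)\leqslant p-2$ such that $Q_G$ is essential in $M(\deg_G)$. Let $U_1,\ldots,U_m$ be disjoint sets of at most $p-1$ vertices each. Then the union of $G$ with the cliques on $U_1,\ldots,U_m$ is $(p-1)$-choosable.*

The condition that the number of colours be one less than a prime is analogous to that in the coloured Tverberg theorem of Blagojević, Matschke and Ziegler [BMZ]. The proof needs a lemma, which is a form of the Clebsch–Gordan splitting.

**Lemma 2.1.** *Let $w'$ arise from $w$ by adding 1 at two distinct vertices $u$ and $v$, and suppose that $w'(u)+w'(v)\leqslant p-1$. If $P$ is essential in $M(w)$, then $(x_u-x_v)P$ is essential in $M(w')$.*

*Proof.* Write $x=x_u$, $y=x_v$, $a=w'(u)$ and $b=w'(v)$. By (2.1), it suffices to find a morphism which is a left inverse of multiplication by $x-y$. We may ignore the other variables.

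Let $\rho(f)=f(x,x)$. As $a+b<p$, all the coefficients $\binom{a+b}j$ with $0\leqslant j\leqslant a+b$ are nonzero in $F$. So we can define a linear map $\sigma$ on the polynomials in $x$ of degree at most $a+b$ by comparing coefficients of powers of $z$ in
$$\sigma\big((x+z)^{a+b}\big)=(x+z)^a(y+z)^b .$$
Then $\rho\sigma$ is the identity. Also $\sigma$ commutes with $D$, because $D$ acts as $\partial/\partial z$ on both $(x+z)^{a+b}$ and $(x+z)^a(y+z)^b$. Therefore $f\mapsto(f-\sigma\rho f)/(x-y)$ is the required morphism. ∎

*Proof of Theorem 2.1.* By adding further sets and isolated vertices, we may assume that the $U_i$ partition $V(G)$ and all have size $p-1$. In particular $|V(G)|$ is even.

Attach new leaves to the vertices of $G$ until each of these vertices has degree $p-2$, and call the result $G'$. By Lemma 2.1, $Q_{G'}$ is essential in
$$M(\deg_{G'})=E\otimes E'.$$
Here $E=W^{\otimes V(G)}$, where $W$ is the space of polynomials of degree at most $p-2$ in one variable, and $E'$ involves only the variables of the new leaves.

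We regard these spaces as modules over $\Lambda=F[D]/(D^p)$, with $D$ acting on tensor products by the Leibniz rule. Recall that the tensor product of a free module with any module is free. The polynomials of degree at most $p-1$ in one variable form a copy of $\Lambda$, so there are exact sequences
$$0\to W\to\Lambda\to F\to0\quad\text{and}\quad0\to F\to\Lambda\xrightarrow{D}W\to0 .$$
Tensor the first with $W$ and compare it with the second. Schanuel's lemma gives
$$(W\otimes W)\oplus\Lambda\cong F\oplus(\Lambda\otimes W).$$
By the uniqueness of the Jordan form, $W\otimes W$ is the direct sum of $F$ and a free module. Hence so is $E$.

Put $V=V_{U_1}\cdots V_{U_m}$. For $f\in E$, let $\delta(f)$ be the coefficient of $\prod_{v\in V(G)}x_v^{p-2}$ in $fV$. Up to sign, $\delta$ is the tensor product of the determinant functionals on the spaces $W^{\otimes U_i}$. As $D$ has trace zero on $W$, we get $\delta D=0$. Moreover $DV=0$ and
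$$\delta(V)=\pm((p-1)!)^m\neq0 .$$
Thus $E=FV\oplus\ker\delta$ as modules, and so $\ker\delta$ is free.

Suppose that $(\delta\otimes1)Q_{G'}=0$. Then $Q_{G'}$ lies in the free module $(\ker\delta)\otimes E'$. Since $DQ_{G'}=0$, it lies in the image of $D$, which is impossible.

So $(\delta\otimes1)Q_{G'}\neq0$. As $Q_G$ divides $Q_{G'}$, the homogeneous polynomial $Q_GV$ has a monomial with all exponents at most $p-2$ whose coefficient is nonzero modulo $p$, and hence nonzero in $\mathbb Z$. The Combinatorial Nullstellensatz [A99] states that if a monomial $\prod x_v^{k_v}$ of maximal total degree occurs in a polynomial, then the polynomial does not vanish identically on any grid $\prod A_v$ with $|A_v|>k_v$. Applying this over $\mathbb Q$, with the lists as the sets $A_v$, we obtain the desired colouring. ∎

## 3. Reductions of Graph Polynomials

Lemma 2.1 lets us discard an edge whose ends have degree sum at most $p-1$. When there is no such edge, we shall lower some degrees by antisymmetrizing and dividing by a Vandermonde product.

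A *configuration* is a loopless multigraph $H$ together with a partition of its vertices into *cells*, such that vertices in the same cell have the same degree. A vertex is *single* if it forms a cell by itself. The *weight* of a cell $S$, and of each $v\in S$, is
$$w(v)=\deg v-|S|+1 .$$
Let $\Gamma$ be the group of permutations preserving every cell, and put
$$\Phi=\frac{\sum_{\gamma\in\Gamma}\operatorname{sgn}(\gamma)\,\gamma Q_H}{\prod_SV_S}\in M(w).$$
The configuration is *good* if $\Phi$ is essential in $M(w)$. A graph is regarded as a configuration in which all vertices are single, so that $\Phi=Q_H$. An edgeless graph is good.

We use the following moves.

(a) Attach a new leaf to a single vertex, or add or remove an isolated single vertex.

(b) Unite some single vertices of equal degree into one cell.

(c) If distinct cells $S$ and $S'$ are completely joined and their weights have sum at most $p-1$, delete one edge $uv$ for each $u\in S$ and $v\in S'$. We call this *separating* $S$ from $S'$.

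(d) Let $v$ lie in a cell $S$ with $|S|\geqslant2$, and let $a$ be a single vertex not adjacent to $v$. Suppose that each $u\in S\setminus\{v\}$ has an edge $uy_u$, where $y_u$ is either $a$ or a single vertex of degree one. Delete these edges and the vertices $y_u\neq a$, remove $v$ from $S$, and identify $v$ with $a$. We call this *releasing $v$ onto $a$*.

(e) If $|S|<p$ and any two vertices of the cell $S$ are joined by exactly one edge, delete those edges and identify all of $S$ to a single vertex.

**Lemma 3.1.** *If a move produces a good configuration, then the original configuration is good.*

*Proof.* Let $\Phi'$ and $w'$ belong to the new configuration. In case (c) we have
$$\Phi=\pm\Phi'\prod_{u\in S,\,v\in S'}(x_u-x_v),$$
since the product is $\Gamma$-invariant. So we may apply Lemma 2.1 to one factor at a time.

In each of the other cases we give a morphism $M(w)\to M(w')$ sending $\Phi$ to a nonzero multiple of $\Phi'$. This suffices by (2.1).

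For (a), multiply by the factor of the new edge; isolated vertices change nothing. For (b), antisymmetrize over the new cell $S$ and divide by $V_S$.

For (d), substitute $x_a$ for $x_v$ and for every $x_{y_u}$. The polynomial $Q_H$ has the factor $\prod_{u\in S\setminus\{v\}}(x_u-x_{y_u})$, so the substitution kills every term $\gamma Q_H$ with $\gamma(v)\neq v$. In the other terms this factor becomes $\prod_u(x_u-x_a)$, which cancels the image of $V_S/V_{S\setminus\{v\}}$. Thus $\Phi$ goes to $\pm\Phi'$. If exactly $l$ of the $y_u$ differ from $a$, then the identified vertex has degree
$$\deg v+\deg a-(|S|-1-l)=w(v)+w(a)+l .$$
All other weights are unchanged, so the substitution does map $M(w)$ into $M(w')$.

For (e), set all the variables $x_v$ ($v\in S$) equal. As $V_S$ is a factor of $Q_H$, this sends $\Phi$ to $\pm|S|!\,\Phi'$. The new vertex has degree $\sum_{v\in S}w(v)$, as required. ∎

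**Lemma 3.2.** *Let $s\geqslant g\geqslant2$ and $c$ be integers, and let $v_1,\ldots,v_s,a_1,\ldots,a_{s-g}$ be distinct single vertices. Suppose that $\deg v_i\leqslant c+g$ for all $i$, and that each $v_i$ with $i>s-g$ has at least $\deg v_i-c$ neighbours among the $a_j$. Then moves* (a) *and* (b) *turn $\{v_1,\ldots,v_s\}$ into a cell of weight $c$ having distinct edges $e_{ij}$ $(1\leqslant j<i\leqslant s)$, where $e_{ij}$ joins $v_i$ either to $a_j$ or to a new leaf.*

*Proof.* Attach $c+s-1-\deg v_i$ leaves to $v_i$. For $i\leqslant s-g$ this number is at least $s-g-1\geqslant i-1$. For $i>s-g$ it is at least $s-1-n_i\geqslant0$, where $n_i$ is the number of neighbours of $v_i$ among the $a_j$. In both cases there are enough edges. All the degrees are now $c+s-1$, so the cell has weight $c$. ∎

We call the last $g$ vertices $v_i$ the *cores* of the cell and the others its *helpers*. The vertex $a_j$ is the *tag* of the helper $v_j$, and the edges $e_{ij}$ are *reserved*.

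As long as its reserved edges are kept, the cell can be dissolved by releasing $v_1,\ldots,v_{s-1}$ in this order. Each helper is released onto its tag, and each core onto a new isolated vertex. We need only check that, when a helper is released, its tag is single and not adjacent to it.

## 4. Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Join $x,y\in\mathbb Z/(3q+1)\mathbb Z$ when $y-x\in\{q+1,\ldots,2q\}$. This defines a $q$-regular graph.

Suppose that nonempty sets $A$ and $B$ are completely joined in it, where without loss of generality $0\in A$. Represent $B$ in the interval $[q+1,2q]$, fix $b\in B$, and represent $A$ in $[b-2q,b-q-1]$. The set $B-A$ of integers lies in $[2,3q-1]$, and hence in $[q+1,2q]$. Therefore $|A|+|B|-1\leqslant q$.

Next, choose one point from each of the arcs $[0,q-1]$, $[q,2q-1]$ and $[2q,3q]$. The three cyclic gaps are each at most $2q$, and their sum is $3q+1$. So one gap lies in $[q+1,2q]$, and two of the points are adjacent.

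Replace each vertex by $r$ nonadjacent twins. We get a $qr$-regular graph $R$ of order $n=(3q+1)r$ with $\omega_b(R)=(q+1)r$. Its vertices fall into three blocks, of sizes $qr$, $qr$ and $(q+1)r$, which have no independent transversal.

Put $k=\lceil n/2\rceil-1\geqslant(q+1)r$. We enlarge the blocks by the operation of Haxell and Wdowinski [HW]; compare also [ST]. Start with $R$. If there is a block $X$ with $qr\leqslant|X|<k$, add a disjoint copy of $R$, and distribute the vertices of $X$ among its three blocks. Since $2k-(2q+1)r<qr$, we can bring two of these blocks to size exactly $k$. The third then has size $n+|X|-2k>|X|$.

There is still no independent transversal. One containing a vertex of $X$ would give an independent transversal of the old blocks, and one avoiding $X$ would give an independent transversal of the new copy of $R$.

After finitely many steps we have a disjoint union $G$ of copies of $R$ whose blocks all have size at least $k$. For any $k'\leqslant k$, choose $k'$ vertices from each block and extend these sets to a partition into $k'$-sets, adding isolated vertices if necessary. A colour class of a strong $k'$-colouring would contain an independent transversal of the blocks. Hence $s\chi(G)\geqslant k+1$. ∎

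*Proof of Theorem 1.2.* Necessity was shown in the derivation of (1.1). For sufficiency put
$$h=\frac{p-1}2,\quad t=\lfloor p^{1/100}\rfloor,\quad g=2t,\quad\lambda=p^{0.9},\quad\kappa=p^{0.95}.$$
All implied constants below are absolute. By Theorem 2.1, it suffices to show that every graph with maximum degree at most $h+t$ and no complete bipartite subgraph of order $p$ is good.

Let $H$ be a counterexample with $|V(H)|+|E(H)|$ minimal. By Lemma 3.1, it has no isolated vertex, and the ends of each edge have degree sum at least $p$. So all its degrees lie between $h-t$ and $h+t$. Neighbourhoods $N(v)$ will always refer to $H$.

Call a single vertex of a configuration *light* if its degree is at most $h-t$. Until the last stage of the proof, all single vertices will have degree at most $h+t$, except momentarily while a cell is being formed. We may therefore use the following facts freely.

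- An edge from a light vertex to a single vertex can be deleted.
- A cell of weight at most $h-t$ can be separated from any single vertex completely joined to it.
- A single vertex becomes light once it has lost $g$ edges.

**Step 1. Clusters.** For a vertex $u$ let
$$R(u)=\{y:\ |N(u)\setminus N(y)|<\lambda\},$$
and call $u$ *tight* if $|R(u)|\geqslant h-2\lambda$. The *cluster* of a tight vertex $u$ is the set $A\cup B$ with *sides*
$$A=\{y:\ |N(u)\setminus N(y)|\leqslant3\kappa\}\quad\text{and}\quad B=\{y:\ |R(u)\setminus N(y)|\leqslant\kappa\}.$$

Counting the edges at $N(u)$ and at $R(u)$ gives $|A|,|B|\leqslant h+O(\kappa)$. Also $R(u)\subseteq A$. There are fewer than $p\lambda=\kappa^2$ nonadjacent pairs in $R(u)\times N(u)$, so $|N(u)\setminus B|<\kappa$. It follows that both sides have size $h+O(\kappa)$, and that
$$|N(y)\triangle B|=O(\kappa)\ \ (y\in A),\qquad|N(y)\triangle A|=O(\kappa)\ \ (y\in B),\tag{4.1}$$
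$$|B\setminus N(y)|>\kappa\ \ (y\notin A),\qquad|A\setminus N(y)|>\kappa\ \ (y\notin B).\tag{4.2}$$

We claim that $A\cap B=\emptyset$. Otherwise, by (4.1), every vertex of the cluster is adjacent to all but $O(\kappa)$ of the others, so the cluster contains a clique $S$ of order $g+1$. Attach leaves to bring the degrees in $S$ to $h+t$, and make $S$ a cell. Its weight is $h-t$.

Separate $S$ from each of its common neighbours in the cluster. These comprise all but $O(g\kappa)$ vertices of the cluster, and they become light. Deleting their edges to single vertices makes every single vertex of the cluster light. Now move (e) turns $S$ into a vertex of degree $O(g^2\kappa)$, which is light too. We can thus reduce $H$ to $H-(A\cup B)$, which is good by minimality. This contradicts Lemma 3.1.

We also claim that there are no $g$ disjoint nonadjacent pairs $a_ib_i$ with $a_i\in A$ and $b_i\in B$. Otherwise choose $g$ vertices of $B$ adjacent to all the $a_i$. With these as cores, Lemma 3.2 gives a cell $S$ of weight $h-t$ having helpers $b_i$ and tags $a_i$.

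Separate $S$ from each of its common neighbours in $A$. None of these is a tag, and they comprise all but $O(g\kappa)$ vertices of $A$. They become light, and by deleting edges between single vertices we make first $B\setminus S$ and then $A$ light. Delete all edges from these vertices to single vertices, and dissolve $S$. The resulting vertices have degree $O(g\kappa)$. So again we can reduce $H$ to $H-(A\cup B)$, a contradiction.

**Step 2. Special vertices and centres.** Fix a maximal family of pairwise disjoint clusters, and let $X$ be its union. The cluster of any tight vertex $u$ meets a member of the family. By (4.1), the sides of these two clusters then agree, in some order, up to $O(\kappa)$ vertices. Hence $u$ has at least $h-O(\kappa)$ neighbours in $X$. From now on, "cluster" means a member of the family.

In each cluster fix a maximum matching of nonadjacent pairs between $A$ and $B$. It has fewer than $g$ pairs, and we call their ends *special*. By König's theorem, we can choose one end of each pair so that the chosen set $C$ meets all nonadjacent pairs in $A\times B$. Then $A'=A\setminus C$ and $B'=B\setminus C$ are completely joined, and $|A'|+|B'|\leqslant p-1$. Put
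$$c=\max\{|A'|,h-t\}\quad\text{and}\quad c'=\max\{|B'|,h-t\}.$$
Both numbers are at most $h+t$, and so
$$c+c'\leqslant p-1.\tag{4.3}$$

The special vertices of a cluster send $O(g\kappa)$ edges out of it. So in every subfamily, some cluster receives only $O(g\kappa)$ edges from special vertices of the other members. We may therefore order the clusters so that each receives $O(g\kappa)$ edges from special vertices of later clusters.

Call $v\in B'$ *admissible* if it is not special and has no special neighbour in $B$ or in a later cluster. All but $O(g\kappa)$ vertices of $B'$ are admissible. For each admissible $v$, fix $\max\{0,\deg_Hv-c\}\leqslant g$ neighbours outside $A'$, and call them its *targets*. Each target is of one of three kinds:

- a vertex of $C\cap A$;
- a special vertex of an earlier cluster;
- a non-special vertex outside $A$.

Make the symmetric definitions for $A'$, using $c'$.

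Starting with $X$, repeatedly add a vertex having at least $\lambda/2$ neighbours in the current set. Let $Z$ be the final set, and put $L=V(H)\setminus Z$. A vertex of $L$ has fewer than $\lambda/2$ neighbours outside $L$, and in particular it is not tight.

Choose a set of *centres* in $L$ such that every vertex of $H$ is adjacent to at most $p^{0.02}$ centres, and every vertex of $L$ is adjacent to at least $g$ centres. To see that such a set exists, take each vertex of $L$ independently with probability $p^{-0.98}$, and apply Chernoff's bound and the Lovász Local Lemma [AS].

**Step 3. Choice of the cells.** By a *unit* we mean a cluster or a centre. Each unit, independently of the others, makes a sequence of picks. Every pick is uniform among the vertices described below, except that special vertices, centres, and vertices already used by the unit as cores, helpers or tags are excluded.

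A centre $u$ first picks $g$ cores in $N(u)\cap L$. For each core $v$ it picks $g$ tags in $(N(v)\cap L)\setminus R(u)$. For each tag $a$ it picks a helper in $(N(u)\cap L)\setminus N(a)$. There are at least $p/3$ options for each core. Since $u$ is not tight, there are at least $\lambda/3$ options for each other pick.

A cluster first picks $g$ pairwise nonadjacent admissible cores in $B'$, and likewise in $A'$. Their non-special targets are the tags of the unit. For each tag $a$ arising from a core in $B'$, it picks a helper in $B'\setminus N(a)$, and it does the same on the other side. By (4.1) and (4.2), there are at least $p/3$ options for each core and at least $\kappa/2$ for each helper.

Let $Y_\alpha$ be the set of cores and helpers picked by the unit $\alpha$, and let $T_\alpha$ be its set of tags. Both sets have size at most $4g^2$. As each vertex is adjacent to at most $p^{0.02}$ centres, every vertex $y$ satisfies
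$$\sum_\alpha\Pr(y\in Y_\alpha)+\sum_{\alpha\text{ a centre}}\Pr(y\in T_\alpha)=O\left(\frac{p^{0.02}g^2}\lambda\right)=O(p^{-0.86}).\tag{4.4}$$
(For the second sum, add over the paths $uvy$ with $u$ a centre. Each contributes at most $(3g/p)(3g/\lambda)$.) For a cluster $\beta$ we have
$$\Pr(y\in T_\beta)\leqslant\frac{3g}p\,|N(y)\cap\beta|.\tag{4.5}$$

Put $l=\lceil p^{0.3}\rceil$. We wish to avoid the following events, in which $\alpha\neq\beta$.

(E1) $Y_\alpha$ meets $Y_\beta\cup T_\beta$.

(E2) $\alpha$ is a centre and $T_\alpha$ meets $T_\beta$.

(E3) $\alpha$ and $\beta$ are clusters which have picked adjacent helpers for a common tag.

(E4) For a given vertex $y$ and $l$ given units, all $l$ sets $Y_\alpha$ meet $N(y)$.

Write $|E|$ for the number of units involved in an event $E$, and put $z_E=e^{|E|}\Pr(E)$. It suffices to show that, for each unit $\alpha$, the sum of the $z_E$ over the events involving $\alpha$ is at most $1/2$. Indeed, the product of the $1-z_{E'}$ over the events $E'$ sharing a unit with $E$ is then at least $e^{-|E|}$, and the general Local Lemma applies.

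Fix $\alpha$. By (4.4), the expected number of other units $\beta$ such that $Y_\alpha\cup T_\alpha$ meets $Y_\beta$, or meets $T_\beta$ with $\beta$ a centre, is $O(g^2p^{-0.86})$. Each vertex of $Y_\alpha$ has $O(\kappa)$ neighbours in clusters other than $\alpha$, and so does each vertex of $T_\alpha$ if $\alpha$ is a centre. By (4.5), the expected number of other clusters having one of these vertices as a tag is $O(g^3\kappa/p)=O(p^{-0.02})$. This accounts for (E1) and (E2).

For (E3), the expected number of pairs consisting of a tag of $\alpha$ and another cluster with the same tag is $O(g^3)$, by (4.5). Condition on the cores, and consider two helpers to be picked for the same tag $a$ in different clusters. Since $\deg_Ha\leqslant h+t$, at least one of the two sides concerned contains $p/8$ non-neighbours of $a$. The helper picked in that side is adjacent to the other helper with probability $O(\kappa/p)$, by (4.1). So these events also contribute $O(p^{-0.02})$.

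For (E4), only $O(p^2)$ vertices $y$ can have a neighbour in $Y_\alpha$. For each of them, (4.4) gives
$$\mu:=\sum_\beta\Pr(Y_\beta\cap N(y)\neq\emptyset)=O(p^{0.14}),$$
and the events belonging to $y$ contribute at most $(e\mu)^l/l!=o(p^{-2})$.

We can therefore fix picks for which none of the events occurs. Put $Y=\bigcup_\alpha Y_\alpha$. Every vertex then has at most $\rho=p^{0.35}$ neighbours in $Y$.

**Step 4. Reduction to an edgeless graph.** First treat the clusters in order. During this stage we delete only edges with an end in the current cluster.

For the current cluster, apply Lemma 3.2 to form a cell $S\subseteq B'$ of weight $c$. Its first helpers are the matching partners of the vertices of $C\cap A$, with those vertices as tags. They are followed by the helpers and the cores picked in $B'$. The hypothesis on the cores holds because each target is either a tag of the cell, or a special vertex of an earlier cluster. In the latter case the edge to it has already been deleted, as we shall see below. Similarly form a cell $S'\subseteq A'$ of weight $c'$.

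By (4.3) we can separate $S$ from $S'$. Both weights are then at most $h+t-g=h-t$. So we can separate $S$ from each vertex of $A'\setminus S'$, and $S'$ from each vertex of $B'\setminus S$. The single vertices of $A'\cup B'$ are now light. Delete all remaining edges between $A'$ and $B'$, between $C\cap A$ and $B'\setminus S$, and between $C\cap B$ and $A'\setminus S'$. No reserved edge has been deleted, and every vertex of the cluster now has degree $O(\kappa)$.

Release the special helpers onto their tags in $C$. This identifies the two ends of each matching pair, and the identified vertices are light. Delete all their edges to single vertices. These include all their edges to later clusters, as was needed above.

Next, for each centre $u$, apply Lemma 3.2 to make $Y_u$ a cell of weight $h-t$, and separate it from $u$. The centres become light. Since (E1) does not occur, all the cells we have formed are disjoint and all their tags are single. The non-single vertices are now exactly those of $Y$.

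We can now delete every edge between single vertices. The single vertices coming from $X$ are light. Each single vertex of $L$ becomes light on losing its edges to $g$ centres. The single vertices of $Z\setminus X$ become light in the order in which they were added, since each loses at least $\lambda/2-\rho\geqslant g$ edges.

Finally we dissolve the remaining cells, one release at a time. Each release is permitted. Indeed, a helper is not adjacent to its tag in $H$, so we need only consider other helpers with the same tag. By (E2), these occur only when both helpers belong to clusters. If the clusters are different, the helpers are nonadjacent by (E3). If they are the same, the edge between the helpers was deleted when $S$ was separated from $S'$.

A tag has at most $\rho$ helpers, because each cell using it has a core adjacent to it. So at all times a single vertex is formed from at most $\rho+2$ vertices of $H$, and it has at most $\rho(\rho+2)=o(p)$ edges to non-single vertices.

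Suppose that there are no edges between single vertices before a release. The release produces one or two new single vertices, each of degree at most $h+o(p)$, while all other single vertices have degree $o(p)$. By move (c) we can delete the edges from the new single vertices to the other single vertices, and then any edges between the new ones. Thus again there are no edges between single vertices.

When all cells have been dissolved we have an edgeless graph, which is good. By Lemma 3.1, $H$ is good. This contradiction proves the theorem. ∎
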